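\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=6.5in,textheight=9in,hcentering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{booktabs,tabularx,enumitem,microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbb X}
\newcommand{\D}{\mathscr D}
\newcommand{\HH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
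\newcommand{\ee}{\mathrm e}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.4em,itemsep=3pt,topsep=5pt}

\title[Plancherel formulas for self-similar measures]{Plancherel formulas for non-spectral self-similar measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\mu=\mu_{\rho,N}$ be the equal-weight self-similar measure with contraction $\rho$ and digits $0,\ldots,N-1$. It has been conjectured that $\mu$ has a frame measure only when it is spectral, that is, when $1/\rho$ is an integer multiple of $N$. We show that many non-spectral members of this family satisfy an exact Plancherel formula: there are weights $w_k\ge0$ such that
\[
 \int|f|^2\,d\mu=\sum_{k\in\Z}w_k\,|\widehat{f\mu}(k)|^2\qquad(f\in L^2(\mu)).
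\]
This holds for every transcendental $\rho<1/(2N-1)$, and whenever $1/\rho>N$ is a Pisot number whose norm is divisible by $N$. For an arbitrary real digit set $\D$ and all but countably many small $\rho$, we prove that a Plancherel measure exists if and only if the Fej\'er kernel of $\D$ solves Tur\'an's extremal problem on $\D-\D$. This condition on the digits is necessary for every $\rho$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\mu$ be a compactly supported Borel probability measure on $\R$, and put
\[
 e_\xi(x)=\ee^{2\pi i\xi x},\qquad
 \widehat{f\mu}(\xi)=\int f\,\overline{e_\xi}\,d\mu\qquad(f\in L^2(\mu)).
\]
Following Dutkay, Han and Weber \cite{DHW}, we call a positive Borel measure $\Gamma$ a \emph{frame measure} for $\mu$, with bounds $0<A\le C<\infty$, if
\[
 A\|f\|_{L^2(\mu)}^2\le\int|\widehat{f\mu}|^2\,d\Gamma\le C\|f\|_{L^2(\mu)}^2
 \qquad(f\in L^2(\mu)).
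\]
It is a \emph{Plancherel measure} if $A=C=1$. A counting measure is a frame measure exactly when the corresponding exponentials form a \emph{Fourier frame}. If $L^2(\mu)$ has an orthonormal basis of exponentials, then $\mu$ is called \emph{spectral}, and the counting measure of the frequencies is a Plancherel measure.

Fix $0<\rho<1$ and a set $\D\subset\R$ of $N\ge2$ digits, and write $\theta=1/\rho$ for the base. The equal-weight self-similar measure $\mu_{\rho,\D}$ is the law of
\[
 X=\sum_{j\ge1}\rho^j\omega_j,
\]
where the $\omega_j$ are independent and uniform on $\D$. For $\D=\{0,\ldots,N-1\}$ we denote it by $\mu_{\rho,N}$.

Jorgensen and Pedersen \cite{JP} found the first singular continuous spectral measure. Dai \cite{Dai}, for $N=2$, and Dai, He and Lau \cite{DHL} proved that $\mu_{\rho,N}$ is spectral precisely when $\theta$ is an integer multiple of $N$. Strichartz \cite{Strichartz00} asked whether the middle-third Cantor measure at least has a Fourier frame. A negative answer was given by de Dios Pont, Liehr and Taylor \cite{PLT} and by Fu, Song and Wang \cite{FSW}. Fu and Wang \cite{FW} and Wang and Tang \cite{WT} extended the obstruction to $N$ digits and to certain bases with a rational power. Wang and Tang also excluded all $\rho>1/N$ by an entropy argument; see \cite{Wang} for higher dimensions. These results led to two conjectures: that $\mu_{\rho,2}$, $\rho<1/2$, has a Fourier frame only when it is spectral \cite[Section~5]{FSW}, and that $\mu_{\rho,N}$ has a frame measure only when it is spectral \cite[Conjecture~5.11]{WT}.

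We prove that even the Plancherel identity does not force spectrality, or any algebraic relation for $\rho$. Recall that a \emph{Pisot number} is a real algebraic integer greater than $1$ whose other conjugates all have modulus less than $1$.

\begin{theorem}\label{thm:main}
Let $N\ge2$ and $\mu=\mu_{1/\theta,N}$. Assume one of the following.
\begin{enumerate}
\item The number $\theta$ is transcendental and $\theta>2N-1$.
\item The number $\theta>N$ is a Pisot number whose norm is divisible by $N$.
\end{enumerate}
Then there are weights $0\le w_k\le1$ such that, for every $f\in L^2(\mu)$,
\begin{equation}\label{eq:plancherel}
 \|f\|_{L^2(\mu)}^2=\sum_{k\in\Z}w_k|\widehat{f\mu}(k)|^2
 \qquad\text{and}\qquad
 f=\sum_{k\in\Z}w_k\widehat{f\mu}(k)\,e_k .
\end{equation}
The second series converges unconditionally in $L^2(\mu)$.
\end{theorem}

Thus one fixed nonnegative multiplier sums the classical Fourier series of every measure $f\mu$ back to $f$. For $N=2$ this applies to almost every Cantor measure that is thinner than the middle-third one, and to the bases $\pi$ and $1+\sqrt3$. For integer bases, condition (ii) reduces to the condition for spectrality.

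As far as we know, the Plancherel measures previously constructed for singular self-similar measures all come from an integer base. They arise from Hadamard triples \cite{JP,LW,DHaL}, from a complementary measure \cite{DHW}, or from the weighted Hadamard condition of Picioroaga and Weber \cite{PW} and Dutkay and Ranasinghe \cite{DR16,DR18}. The non-spectral examples with Fourier frames of Lai and Wang \cite{LaiWang} are Moran measures, and that of Feng and Yi \cite[Example~9.1]{FY} is absolutely continuous. Herr and Weber \cite{HW} obtained Fourier expansions for every singular measure on the circle, but their coefficients are not weighted Fourier coefficients.

For general digits the answer is governed by a classical extremal problem. Put $\Delta=\D-\D$. We call $\D$ a \emph{Tur\'an set} if
\begin{equation}\label{eq:turan}
 p(t)=\sum_{c\in\Delta}p_c\,\ee^{2\pi ict}\ge0\ \text{ on }\R
 \qquad\Longrightarrow\qquad p(0)\le Np_0 .
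\end{equation}
The Fej\'er kernel $|\sum_{d\in\D}\ee^{2\pi idt}|^2$ gives equality. So \eqref{eq:turan} says that this kernel solves Tur\'an's problem for positive definite functions supported on $\Delta$. Integer tiles and finite spectral sets have this property, but they are not the only sets that do; see \cite{KR,KLM}. Let $\ell$ be the diameter of $\D$, and let $g$ be the least distance between two distinct points of $\Delta$.

\begin{theorem}\label{thm:turan}
Let $\D\subset\R$ consist of $N\ge2$ digits. Let $\theta>1+2\ell/g$ be transcendental over $\Q(\D)$, and put $\mu=\mu_{1/\theta,\D}$. The following conditions are equivalent.
\begin{enumerate}
\item The set $\D$ is a Tur\'an set.
\item The measure $\mu$ has a Plancherel measure supported on $g^{-1}\Z$.
\item The measure $\mu$ has a Plancherel measure.
\item For every $\varepsilon>0$, the measure $\mu$ has a frame measure with bounds $1$ and $1+\varepsilon$.
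\end{enumerate}
The implication \textup{(iv)}$\Rightarrow$\textup{(i)} holds for every $\theta>1$.
\end{theorem}

The criterion is finite-dimensional and does not involve $\rho$. It holds for almost every digit set; see Example~\ref{ex:generic}.

For a Pisot base, the Tur\'an condition is replaced by its analogue modulo the norm. Let $\ell_*$ be the largest distance between two consecutive digits.

\begin{theorem}\label{thm:pisot}
Let $\D\subset\Z$ consist of $N\ge2$ digits, and let $\theta>\ell+\ell_*$ be a Pisot number of norm $\pm q$, where $q\in\N$. Suppose that there are numbers $a_0=1$ and $a_1,\ldots,a_{q-1}\ge0$ such that
\begin{equation}\label{eq:modq}
 \sum_{l=0}^{q-1}a_l\,\ee^{2\pi il(d-d')/q}=N\delta_{dd'}\qquad(d,d'\in\D).
\end{equation}
Then $\mu_{1/\theta,\D}$ has a Plancherel measure supported on $\Z$.
\end{theorem}

Condition \eqref{eq:modq} is the one used in \cite{DR16,DR18} for the integer base $q$. It holds if $(q,\D,\mathscr L)$ is a Hadamard triple for some $\mathscr L$, and also if $\D$ tiles $\Z/q\Z$. The theorem shows that the same data give a Plancherel formula for Pisot bases of norm $\pm q$.

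\begin{corollary}\label{cor:conjectures}
Under either assumption of Theorem~\ref{thm:main}, the measure $\mu_{1/\theta,N}$ has a Fourier frame with integer frequencies. It is not spectral unless $\theta$ is an integer. Hence the conjectures of \cite{FSW} and \cite{WT} stated above are false, the latter for every $N\ge2$.
\end{corollary}

We now describe the proof. Let $P_k$ be the projection onto $e_k$. We want to write the identity operator as $\sum_kw_kP_k$. A limit of nearly tight frame measures need not achieve this, since mass can escape to infinity. Instead we subtract positive combinations of the $P_k$ from the identity, one after another. To be able to continue, it is not enough that the remainder is a positive operator. We keep it in a smaller cone, generated by projections that prescribe a character on the first $n$ digits and leave the later digits free.

The main step is to subtract enough from an element of this cone to remove a fixed fraction of the energy of a given function. For this we use a nonnegative trigonometric weight on the integers up to size $\theta^M$, normalized as in Strichartz's asymptotic Plancherel formula \cite{Strichartz90}. An error appears whenever a frequency of the weight is close to a difference of two points of the attractor. For Pisot bases, Garsia's separation argument \cite{Garsia} rules this out. For transcendental bases we cannot rule it out. We use the equality case of \eqref{eq:turan} to confine each error to a block of digits, and then average over widely separated scales.

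Section~\ref{sec:prelim} introduces the cone and recalls the known results that we use. Section~\ref{sec:exhaustion} contains the exhaustion argument and the proof of Theorem~\ref{thm:pisot}. Section~\ref{sec:trans} proves Theorem~\ref{thm:turan} and deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:conjectures}. Section~\ref{sec:examples} gives examples and lists the parameters that are not decided here.

\section{Preliminaries}\label{sec:prelim}

Replacing $\D$ by $u\D+v$, $u\ne0$, changes $\mu_{\rho,\D}$ by an affine map. Frame measures are then dilated by $1/u$ and keep their bounds. Condition \eqref{eq:turan} is unaffected. We therefore assume that $0\in\D$. Characters are always characters of discrete abelian groups, and Haar measures have mass one.

\subsection{The symbolic space}
Let $\Omega=\D^\N$, with the uniform product measure $\PP$. For a word $u\in\D^n$ put $x_u=\sum_{j\le n}\rho^ju_j$, and write $\omega|_n=(\omega_1,\ldots,\omega_n)$. The attractor $K=X(\Omega)$ has diameter
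\[
 \lambda=\frac{\ell}{\theta-1}.
\]
Let $\HH=L^2(\PP)$, and let $\HH_n$ be the subspace of functions of $\omega|_n$. An operator $T$ on $\HH_n$ is given by a matrix, $(Tf)(u)=\sum_vT(u,v)f(v)$. We identify $T$ with the operator $T\otimes I$ on $\HH$, or on $\HH_M$ for $M\ge n$, which acts trivially in the later coordinates. The identity on $\HH_n$ is denoted by $I_n$ when the number of coordinates matters.

Let $P_k$ be the orthogonal projection of $\HH$ onto the span of $e_k(X)$. For $f\in L^2(\mu)$ we have $\langle P_kf(X),f(X)\rangle=|\widehat{f\mu}(k)|^2$. Hence \eqref{eq:plancherel} follows from
\begin{equation}\label{eq:goal}
 \sum_{k\in\Z}w_kP_k=I,\qquad w_k\ge0,
\end{equation}
with convergence in the strong operator topology. The terms are positive, so the order of summation is irrelevant. Testing on $e_k(X)$ shows that $w_k\le1$.

\subsection{Tur\'an sets}
Let $\sA$ be the additive group generated by $1$ and $\D$. Its dual $\widehat\sA$ is a torus, in which the characters $e_t$, $t\in\R$, are dense. A polynomial $p$ as in \eqref{eq:turan} therefore extends to a nonnegative function $p(\psi)=\sum_cp_c\psi(c)$ on $\widehat\sA$. We denote the trivial character by $\ind$. The following is the usual linear programming duality for Tur\'an's problem; compare \cite{KLM}.

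\begin{lemma}\label{lem:dual}
The set $\D$ is a Tur\'an set if and only if there are finitely many characters $\psi_0=\ind,\psi_1,\ldots$ of $\sA$ and weights $a_0=1$, $a_l\ge0$, such that
\begin{equation}\label{eq:hadamard}
 \sum_la_l\psi_l(d-d')=N\delta_{dd'}\qquad(d,d'\in\D).
\end{equation}
\end{lemma}
\begin{proof}
If \eqref{eq:hadamard} holds and $p\ge0$, then $p(\ind)\le\sum_la_lp(\psi_l)=Np_0$.

Conversely, consider the real vector space of functions $h$ on $\Delta$ with $h(-c)=\overline{h(c)}$. The restrictions $\psi|_\Delta$ form a compact set in the hyperplane $h(0)=1$, so they generate a closed convex cone. Condition \eqref{eq:hadamard} says that $N\delta_0-1$ lies in this cone. If it does not, some functional $h\mapsto\sum_cp_ch(c)$, with $p_{-c}=\overline{p_c}$, is nonnegative on the cone and negative at $N\delta_0-1$. This contradicts \eqref{eq:turan}.
\end{proof}

\subsection{Cylinder projections}\label{sec:cone}
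In this subsection and in Section~\ref{sec:exhaustion} we work under two assumptions.
\begin{enumerate}[label=\textup{(A\arabic*)},leftmargin=3em]
\item Distinct digits differ by at least $1$, and $\theta>\ell+\ell_*$.
\item There is an additive group $G\subset\R$ with $\Z\cup\D\subset G$ and $\theta G\subset G$. There are finitely many characters $\psi_0=\ind,\psi_1,\ldots$ of $G$, all trivial on $\theta G$, and weights $a_0=1$, $a_l\ge0$, which satisfy \eqref{eq:hadamard}.
\end{enumerate}
The groups $G_n=\rho^nG$, $n\ge0$, increase with $n$, and $x_u\in G_n$ for $u\in\D^n$.

\begin{lemma}\label{lem:rigid}
Let $0\le n\le M$ and $u,v\in\D^M$. If $x_u-x_v\in G_n$, then $u_j=v_j$ for $n<j\le M$.
\end{lemma}
\begin{proof}
Otherwise let $j>n$ be the last index with $u_j\ne v_j$. Then $\rho^j(u_j-v_j)\in G_{j-1}$, that is, $u_j-v_j\in\theta G$. It follows that $\sum_la_l\psi_l(u_j-v_j)=\sum_la_l>0$, contrary to \eqref{eq:hadamard}.
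\end{proof}

Let $\XX_n$ be the compact group of characters of $G_n$ that are trivial on $\Z$. Restriction maps $\XX_{n+1}$ onto $\XX_n$. For a character $\chi$ of $G_n$, or of a larger group, define the \emph{cylinder projection} $\Pi_{n,\chi}$ by
\[
 \Pi_{n,\chi}(u,v)=N^{-n}\chi(x_u-x_v)\qquad(u,v\in\D^n).
\]
On $\HH_n$ it projects onto the function $u\mapsto\chi(x_u)$. In particular $\Pi_{0,\chi}=I$. For $\chi=e_\xi$ we write $\Pi_{n,\xi}$.

Let $\cP_n$ be the convex cone generated by the $\Pi_{n,\chi}$, $\chi\in\XX_n$, and let $\cW_n$ be its real linear span. The generators form a compact set of matrices of trace one. Hence $\cP_n$ is closed, and it contains the integrals of the generators against finite positive measures. For operators on $\HH_n$ we write
\[
 S\preceq T\qquad\text{if}\qquad T-S\in\cP_n .
\]
This implies $S\le T$ in the usual sense. Finally, let $\cP_\infty$ be the cone of all strongly convergent sums $\sum_nT_n$ with $T_n\in\cP_n$. By collecting terms of the same level, we see that $\cP_\infty$ is closed under strongly convergent countable sums.

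\begin{lemma}\label{lem:tree}
The cones have the following properties.
\begin{enumerate}
\item For $n\ge1$ we have $\cP_{n-1}\subset\cP_n$, and $\Pi_{n,\chi}\preceq\Pi_{n-1,\chi}\preceq I$ for $\chi\in\XX_n$.
\item For each $n$ there is a constant $C_n$ such that $S\preceq C_n\|S\|I$ for all $S\in\cW_n$.
\item For all $n\ge0$ and $k\in\Z$ we have $\Pi_{n,k}-P_k\in\cP_\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
The character $\psi_{l,n}(x)=\psi_l(\theta^nx)$ of $G_n$ is trivial on $G_{n-1}$, so it belongs to $\XX_n$. For $u,v\in\D^n$ we have $\psi_{l,n}(x_u-x_v)=\psi_l(u_n-v_n)$. Thus \eqref{eq:hadamard} gives
\[
 \Pi_{n-1,\chi}=\sum_la_l\,\Pi_{n,\chi\psi_{l,n}}\qquad(\chi\in\XX_n).
\]
The term with $l=0$ is $\Pi_{n,\chi}$. This proves (i) by induction.

Choose a basis of $\cW_n$ among the generators. By (i), both $I+\Pi$ and $I-\Pi$ lie in $\cP_n$ for each element $\Pi$ of the basis. Hence $I$ is an interior point of $\cP_n$ in $\cW_n$, which is (ii).

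If $f\in\HH_m$ and $j\ge m$, then $\Pi_{j,k}f$ is the projection of $f$ onto $e_k(x_{\omega|_j})$. This function tends uniformly to $e_k(X)$, so $\Pi_{j,k}\to P_k$ strongly. Therefore
\[
 \Pi_{n,k}-P_k=\sum_{j>n}(\Pi_{j-1,k}-\Pi_{j,k}),
\]
and (iii) follows from (i).
\end{proof}

\subsection{Known results}
The first result is the entropy theorem of Wang and Tang, in the form derived in \cite[Theorem~1.1 and Section~5.2]{WT}; see also \cite[Theorem~1.1]{Wang}. It is needed only for the implication (iv)$\Rightarrow$(i) of Theorem~\ref{thm:turan}.

\begin{theorem}\label{thm:WT}
Let $0<\rho<1$, and let $\D\subset\R$ be finite. If $\mu_{\rho,\D}$ has a frame measure, then each digit $\omega_n$ agrees almost surely with a Borel function of $X$.
\end{theorem}

The second is a special case of the sampling theorem of Freeman and Speegle \cite{FS}. It is needed only for Corollary~\ref{cor:conjectures}.

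\begin{theorem}\label{thm:FS}
Let $(y_k)_{k\in\Z}$ be unit vectors in a separable Hilbert space, and suppose that $(\sqrt{w_k}\,y_k)_{k\in\Z}$ is a frame for some $w_k\ge0$. Then $(y_{k_i})_i$ is a frame for some sequence of integers $k_i$, possibly with repetitions.
\end{theorem}

\section{The exhaustion argument and Pisot bases}\label{sec:exhaustion}

Assumptions (A1) and (A2) remain in force.

\subsection{Exhausting the identity}
The next proposition reduces \eqref{eq:goal} to a statement about finitely many digits.

\begin{proposition}\label{prop:exhaust}
Suppose that there is $0<\kappa\le1$ with the following property. For all $n,m\ge0$, $T\in\cP_n$, $f\in\HH_m$ and $\varepsilon>0$, there are $M\ge n$ and a summable sequence $\gamma_k\ge0$ such that
\begin{equation}\label{eq:capture}
 \sum_{k\in\Z}\gamma_k\Pi_{M,k}\preceq T+\varepsilon I
 \qquad\text{and}\qquad
 \sum_{k\in\Z}\gamma_k\langle P_kf,f\rangle\ge\kappa\langle Tf,f\rangle-\varepsilon .
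\end{equation}
Then there are weights $w_k$ satisfying \eqref{eq:goal}.
\end{proposition}
\begin{proof}
Choose a countable dense subset of $\HH$ contained in $\bigcup_m\HH_m$. Let $(f_j)_{j\ge0}$ be a sequence in which each of its elements occurs infinitely often. Put $\varepsilon_j=4^{-j}$. We construct operators $S_j$, each a summable nonnegative combination of the $P_k$, such that
\begin{equation}\label{eq:remainder}
 I-S_j=\varepsilon_jI+T_j,\qquad T_j\in\cP_\infty .
\end{equation}
We start with $S_0=T_0=0$.

Suppose that \eqref{eq:remainder} holds. Since $\frac12\varepsilon_jI+T_j\ge\frac12(I-S_j)$, the series defining $T_j$ has a partial sum $T_j'$ for which $T=\frac12\varepsilon_jI+T_j'$ satisfies
\[
 \langle Tf_j,f_j\rangle\ge\tfrac13\langle(I-S_j)f_j,f_j\rangle .
\]
Apply \eqref{eq:capture} to $T$, $f_j$ and $\varepsilon=\varepsilon_j/4$, and put $S_{j+1}=S_j+\sum_k\gamma_kP_k$. Then \eqref{eq:remainder} holds at step $j+1$ with
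\[
 T_{j+1}=(T_j-T_j')+\Bigl(T+\tfrac14\varepsilon_jI-\sum_k\gamma_k\Pi_{M,k}\Bigr)+\sum_k\gamma_k(\Pi_{M,k}-P_k).
\]
All three terms belong to $\cP_\infty$, the last by Lemma~\ref{lem:tree}(iii). Moreover,
\begin{equation}\label{eq:decay}
 \langle(I-S_{j+1})f_j,f_j\rangle\le\Bigl(1-\frac\kappa3\Bigr)\langle(I-S_j)f_j,f_j\rangle+\frac{\varepsilon_j}4 .
\end{equation}

The operators $S_j$ increase and are bounded by $I$. They converge strongly to an operator $S=\sum_kw_kP_k\le I$ with $w_k\ge0$. Fix $f$ in the dense set, and let $j\to\infty$ in \eqref{eq:decay} through the indices with $f_j=f$. We obtain $\langle(I-S)f,f\rangle=0$. Hence $S=I$.
\end{proof}

\subsection{Weights at a single scale}\label{sec:scale}
Consider a nonnegative trigonometric polynomial on $\XX_n$,
\[
 W(\chi)=\sum_{z\in Z}W_z\,\overline{\chi(z)},
\]
where $Z\subset G_n$ is finite and its elements are distinct modulo $\Z$. Define
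\begin{equation}\label{eq:TW}
 T_W=N^n\int_{\XX_n}W(\chi)\,\Pi_{n,\chi}\,d\chi=\sum_{z\in Z}W_z\tau_z,
 \qquad
 \tau_z(u,v)=\begin{cases}1,&x_u-x_v-z\in\Z,\\0,&\text{otherwise}.\end{cases}
\end{equation}
By Lemma~\ref{lem:rigid}, the same formula gives the matrix of $\tau_z$ on $\HH_M$ for every $M\ge n$.

The measures $W\,d\chi$ are weak-$*$ dense among the finite positive measures on $\XX_n$. Hence the operators $T_W$ are dense in $\cP_n$. By Lemma~\ref{lem:tree}(ii), \emph{it suffices to verify \eqref{eq:capture} for $T=T_W$.}

By (A1) we have $\lambda<1$. Fix a number $0<\delta\le1-\lambda$, to be specified later in terms of $\theta$ and $\D$ only. Choose a Schwartz function $\varphi\ge0$ with $\int\varphi=1$ such that
\[
 \Phi(x)=\int_\R\varphi(\xi)\ee^{2\pi i\xi x}\,d\xi
\]
is supported in $(-\delta,\delta)$. Put
\[
 \kappa=\int_\R\varphi(\xi)|\widehat\mu(\xi)|^2\,d\xi .
\]
Since $\varphi$ has only isolated zeros, $0<\kappa\le1$. For $M\ge\max\{n,1\}$ define the summable nonnegative weights
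\[
 \gamma_k^M=(N\rho)^M\varphi(\rho^Mk)\,W(e_k)\qquad(k\in\Z).
\]
Poisson's formula gives
\begin{equation}\label{eq:poisson}
 \sum_{k\in\Z}\gamma_k^M\ee^{2\pi ikx}=N^M\sum_{z\in Z}W_z\Phi_M(x-z),
 \qquad \Phi_M(x)=\sum_{m\in\Z}\Phi\bigl(\theta^M(x-m)\bigr).
\end{equation}
We have $|\Phi_M|\le1$, and $\Phi_M(x)=0$ if $\dist(x,\Z)\ge\delta\rho^M$.

We first show that these weights give the second inequality in \eqref{eq:capture}. A \emph{piece of level $j$} is a set $m+x_u+\rho^jK$ with $m\in\Z$ and $u\in\D^j$. These pieces cover $K+\Z$. By (A1) and induction on $j$, the convex hulls of pieces with different labels $(m,u)$ are at distance at least $(1-\lambda)\rho^j$. Every gap of $K$ has length at most $\rho(\ell_*-\lambda)$. The inequality $\theta>\ell+\ell_*$ is equivalent to
\begin{equation}\label{eq:gap}
 \rho(\ell_*-\lambda)<1-\lambda .
\end{equation}

Given $z\in G_n$, call $\omega\in\Omega$ \emph{matched} if $x_{\omega|_n}-x_v-z\in\Z$ for some $v\in\D^n$. Such a word $v$ is unique, by Lemma~\ref{lem:rigid} applied with $G_0$.

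\begin{lemma}\label{lem:null}
Let $z\in G_n$. The set $B$ of unmatched $\omega$ with $X(\omega)-z\in K+\Z$ has probability zero.
\end{lemma}
\begin{proof}
Suppose not. By martingale convergence, there is $\omega\in B$ such that the conditional probability of $B$ given the prefix $\omega|_j$ tends to $1$. Write $X(\omega)-z=m+X(\omega')$ with $m\in\Z$, and put
\[
 r_j=\theta^j\bigl(x_{\omega|_j}-x_{\omega'|_j}-z-m\bigr).
\]
We claim that $r_j\to0$.

By \eqref{eq:gap}, every large $L$ satisfies $\rho(\ell_*-\lambda)+2\lambda\rho^L<1-\lambda$. Fix such an $L$. For large $j$, the set $B$ meets every cylinder of length $j+L$ that extends $\omega|_j$. Consider
\[
 E=\{X(\omega'')-z:\omega''\in B,\ \omega''|_j=\omega|_j\},\qquad K'=x_{\omega|_j}-z+\rho^jK .
\]
Then $E\subset K'\cap(K+\Z)$, and each point of $K'$ is within $\lambda\rho^{j+L}$ of $E$. Every gap of $\overline E$ therefore has length at most $\rho^{j+1}(\ell_*-\lambda)+2\lambda\rho^{j+L}<(1-\lambda)\rho^j$. So $E$ lies in a single piece of level $j$. This is the piece containing $X(\omega)-z$, namely $K'-\rho^jr_j$. Since $E$ comes within $\lambda\rho^{j+L}$ of both extreme points of $K'$, we get $|r_j|\le\lambda\rho^L$. This proves the claim.

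Now $r_{j+1}-\theta r_j=\omega_{j+1}-\omega'_{j+1}$ is either zero or at least $1$ in modulus. Hence $r_{j+1}=\theta r_j$ for all large $j$, and $r_j\to0$ forces $r_j=0$ for all large $j$. For such $j$ we have $x_{\omega|_j}-x_{\omega'|_j}=z+m\in G_n$. Lemma~\ref{lem:rigid} gives $x_{\omega|_n}-x_{\omega'|_n}=z+m$. Thus $\omega$ is matched, a contradiction.
\end{proof}

\begin{lemma}\label{lem:energy}
For every $f\in\bigcup_m\HH_m$,
\[
 \lim_{M\to\infty}\sum_{k\in\Z}\gamma_k^M\langle P_kf,f\rangle=\kappa\langle T_Wf,f\rangle .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:TW} and \eqref{eq:poisson}, it is enough to show that, for each $z\in Z$,
\begin{equation}\label{eq:kernel}
 N^M\iint\Phi_M\bigl(X(\omega)-X(\omega')-z\bigr)f(\omega')\overline{f(\omega)}\,d\PP(\omega')\,d\PP(\omega)
 \longrightarrow\kappa\langle\tau_zf,f\rangle .
\end{equation}
Take $M\ge n$ so large that $f\in\HH_M$.

Suppose that $\omega$ is matched by $v$, and put $\widetilde\omega=v\omega_{n+1}\omega_{n+2}\cdots$. Then $X(\omega)-z\equiv X(\widetilde\omega)$ modulo $\Z$. Since $\delta\le1-\lambda$, the kernel in \eqref{eq:kernel} vanishes unless $\omega'|_M=\widetilde\omega|_M$. In that case it equals $\Phi(Y-Y')$, where $Y=\sum_{j\ge1}\rho^j\omega_{M+j}$ and $Y'$ is defined in the same way from $\omega'$. These variables are independent and have law $\mu$, so $\Phi(Y-Y')$ has mean $\kappa$. The matched sequences therefore contribute exactly
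\[
 \kappa\int_{\{\omega\text{ matched}\}}f(\widetilde\omega)\overline{f(\omega)}\,d\PP(\omega)=\kappa\langle\tau_zf,f\rangle .
\]

For any $\omega$, the interval of radius $\delta\rho^M$ about $X(\omega)-z$ meets at most two pieces of level $M$. So the kernel is nonzero only on a set of $\omega'$ of probability at most $2N^{-M}$. The unmatched sequences thus contribute at most
\[
 2\|f\|_\infty^2\,\PP\bigl(\omega\text{ is unmatched and }\dist(X(\omega)-z,K+\Z)<\delta\rho^M\bigr).
\]
This tends to zero by Lemma~\ref{lem:null}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pisot}}
For a Pisot base, the weights $\gamma_k^M$ give the first relation in \eqref{eq:capture} with no error.

\begin{proof}[Proof of Theorem~\ref{thm:pisot}]
Assumption (A1) holds by hypothesis. Take $G=\Z[\theta]$. The minimal polynomial of $\theta$ has constant term $\pm q$, so the inclusion $\Z\subset G$ induces an isomorphism $\Z/q\Z\cong G/\theta G$. Thus \eqref{eq:modq} gives (A2).

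Let $\varsigma$ range over the nonidentity embeddings of $\Q(\theta)$ in $\mathbb C$, and put
\[
 \delta_0=\prod_\varsigma\Bigl(1+\frac{\ell}{1-|\varsigma(\theta)|}\Bigr)^{-1},\qquad
 \delta=\min\{\delta_0,1-\lambda\}.
\]
Fix $W$ as in Section~\ref{sec:scale}. For $z\in Z$, $M\ge n$, $u,v\in\D^M$ and $m\in\Z$, the number
\[
 r=\theta^M(x_u-x_v-z-m)=\sum_{j=1}^M(u_j-v_j)\theta^{M-j}-\theta^M(z+m)
\]
belongs to $\Z[\theta]$. If $|r|<1$, then $|m|\le|z|+2$. For all $M$ larger than a bound depending only on $Z$, it follows that
\[
 |\varsigma(r)|\le\frac{\ell}{1-|\varsigma(\theta)|}+|\varsigma(\theta)|^M\bigl(|\varsigma(z)|+|z|+2\bigr)\le\frac{\ell}{1-|\varsigma(\theta)|}+1 .
\]
The norm of a nonzero algebraic integer has modulus at least $1$. Hence either $r=0$ or $|r|\ge\delta_0$, and consequently
\[
 \Phi_M(x_u-x_v-z)=\tau_z(u,v)\qquad(u,v\in\D^M).
\]
By \eqref{eq:poisson}, this says that $\sum_k\gamma_k^M\Pi_{M,k}=T_W$ for all large $M$. Together with Lemma~\ref{lem:energy}, we obtain \eqref{eq:capture} for $T=T_W$. The constant $\kappa$ does not depend on $W$, so Proposition~\ref{prop:exhaust} applies.
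\end{proof}

\section{Transcendental bases and the Tur\'an condition}\label{sec:trans}

In Sections~\ref{sec:product}--\ref{sec:sufficiency} we assume the hypotheses of Theorem~\ref{thm:turan}, together with condition (i). After dividing the digits by $g$, we may assume that $g=1$. Then $\theta>1+2\ell$, so (A1) holds and $\lambda<1/2$.

\subsection{The product structure}\label{sec:product}
Take $G=\sum_{j\ge0}\theta^j\sA$. The sum is direct because $\theta$ is transcendental over $\Q(\D)$. Hence $G/\theta G\cong\sA$, and (A2) follows from Lemma~\ref{lem:dual}.

For $\psi\in\widehat\sA$, let $Q_\psi$ be the projection on $\HH_1$ with matrix $N^{-1}\psi(d-d')$. We write $Q_t$ when $\psi=e_t$, and $Q=Q_{\ind}$ for the projection onto the constants. Since $G_n=\bigoplus_{j\le n}\rho^j\sA$, with $\Z$ contained in the summand $j=0$, the generators of $\cP_n$ are exactly the products
\[
 Q_{\psi_1}\otimes\cdots\otimes Q_{\psi_n},\qquad\psi_1,\ldots,\psi_n\in\widehat\sA .
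\]
It follows that $\preceq$ is preserved by permutations of the coordinates, and by tensor products with elements of the cones. Also $\Pi_{n,\xi}=Q_{\rho\xi}\otimes\cdots\otimes Q_{\rho^n\xi}\in\cP_n$ for every real $\xi$. We use these facts freely.

For $c\in\Delta$, let $\sigma_c$ be the matrix whose $(d,d')$ entry is $1$ if $d-d'=c$ and $0$ otherwise. Then
\begin{equation}\label{eq:sigma}
 \sigma_c=N\int_{\widehat\sA}\overline{\psi(c)}\,Q_\psi\,d\psi,\qquad
 I=\sigma_0=N\int_{\widehat\sA}Q_\psi\,d\psi .
\end{equation}
For a word $c\in\Delta^s$ put $\sigma_c=\sigma_{c_1}\otimes\cdots\otimes\sigma_{c_s}$. We write $\re E=(E+E^*)/2$ for an operator $E$.

Take $\delta=(1-2\lambda)/2$ in Section~\ref{sec:scale}. For $r\in\R$ and $t\ge0$ define
\begin{equation}\label{eq:F}
 F_{t,r}=\int_\R\varphi(\xi)\ee^{-2\pi ir\xi}\,\Pi_{t,\xi}\,d\xi,\qquad F_t=F_{t,0}.
\end{equation}
The matrix of $F_{t,r}$ is $N^{-t}\Phi(x_u-x_v-r)$, and $0\preceq F_t\preceq I$.

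The intervals
\begin{equation}\label{eq:intervals}
 m+\sum_{j\le M}\rho^jc_j+\rho^M[-\lambda,\lambda],\qquad(m,c)\in\Z\times\Delta^M,
\end{equation}
are at mutual distance at least $(1-2\lambda)\rho^M=2\delta\rho^M$. This follows by induction from $g=1$ and $\rho(\ell+\lambda)=\lambda$. Their union decreases to $K-K+\Z$ as $M\to\infty$. Hence every $z\in K-K+\Z$ has a unique expansion
\[
 z\equiv\sum_{j\ge1}\rho^jc_j(z)\pmod\Z,\qquad c_j(z)\in\Delta .
\]
Given $W$, let $Z_*$ be the set of $z\in Z\cap(K-K+\Z)$ whose expansion has infinitely many nonzero digits. These are the frequencies that produce errors.

\begin{lemma}\label{lem:structure}
For all sufficiently large $M$ and all $t\ge0$, there are real numbers $r(z,M)$ such that
\begin{equation}\label{eq:structure}
 \sum_{k\in\Z}\gamma_k^M\Pi_{M+t,k}
 =T_W\otimes I_{M-n}\otimes F_t+\sum_{z\in Z_*}W_z\,\sigma_{c(z)|_M}\otimes F_{t,r(z,M)} .
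\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:poisson}, the left side is $\sum_{z\in Z}W_zE_z$, where $E_z$ has the matrix
\[
 N^{-t}\Phi_M(x_u-x_v-z)\qquad(u,v\in\D^{M+t}).
\]
If $z\notin K-K+\Z$, then $\tau_z=0$, and $E_z=0$ for all large $M$ and all $t$.

Let $z\in K-K+\Z$. The only interval \eqref{eq:intervals} at distance less than $\delta\rho^M$ from $z$ is the one that contains $z$. So the entry of $E_z$ vanishes unless $u_j-v_j=c_j(z)$ for all $j\le M$, and
\[
 E_z=\sigma_{c(z)|_M}\otimes F_{t,r(z,M)},\qquad r(z,M)=\sum_{j\ge1}\rho^jc_{M+j}(z).
\]
If $z\in Z_*$, then $\tau_z=0$ by uniqueness of the expansion. If $z\notin Z_*$, the expansion is finite, and Lemma~\ref{lem:rigid} shows that $c_j(z)=0$ for $j>n$. In this case $r(z,M)=0$ and $\sigma_{c(z)|_M}=\tau_z\otimes I_{M-n}$. Summing over $z$ gives \eqref{eq:structure}.
\end{proof}

\subsection{Localizing the errors}
Each operator $\sigma_c$ has norm one, so the errors in \eqref{eq:structure} are not small. The next two lemmas show that they are concentrated, in the order $\preceq$, on a controlled range of coordinates. The first rests on the equality case of \eqref{eq:turan}.

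\begin{lemma}\label{lem:heavy}
For every $\eta>0$ there are $s\in\N$ and $C<\infty$ such that
\[
 \re(\alpha\sigma_c)\preceq\eta I+C\,(I-Q^{\otimes s})
 \qquad\bigl(c\in(\Delta\setminus\{0\})^s,\ \alpha\in\mathbb C,\ |\alpha|\le1\bigr).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: one variable.} All polynomials in this step are trigonometric polynomials on $\widehat\sA$ with frequencies in $\Delta$, and $\widehat h(c)=\int h(\psi)\overline{\psi(c)}\,d\psi$. Call $p\ge0$ \emph{extremal} if $p(\ind)=N\widehat p(0)$. We claim that there is $0<\beta<1$ such that
\begin{equation}\label{eq:beta}
 p\text{ extremal},\quad|h|\le p,\quad c\in\Delta\setminus\{0\}
 \qquad\Longrightarrow\qquad|\widehat h(c)|\le\beta\,\widehat p(0).
\end{equation}
We may assume that $\widehat p(0)=1$. The pairs $(p,h)$ then form a compact set, and $|\widehat h(c)|\le1$. It remains to exclude equality. If equality holds, we may multiply $h$ by a constant of modulus one so that $\widehat h(c)=1$. Since $|h|\le p$ and $\int p=1$, this forces $h(\psi)=p(\psi)\psi(c)$. Then
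\[
 p+\re h=p(\psi)\bigl(1+\re\psi(c)\bigr)
\]
is nonnegative, has frequencies in $\Delta$, and takes the value $2N$ at $\ind$. Its integral is less than $2$, because $p(\psi)(1-\re\psi(c))$ is a product of two nonzero, nonnegative trigonometric polynomials on a torus. This contradicts \eqref{eq:turan} and proves \eqref{eq:beta}.

\emph{Step 2: several variables.} Let $p\ge0$ be a polynomial on $\widehat\sA^{\,s}$ with frequencies in $\Delta^s$. Applying \eqref{eq:turan} in each variable in turn gives $p(\ind,\ldots,\ind)\le N^s\widehat p(0)$. Suppose that equality holds. For each $j$, the function
\[
 N\int p\,d\psi_j-p|_{\psi_j=\ind}
\]
of the other variables is nonnegative. Its integral is at most $N\widehat p(0)-N^{1-s}p(\ind,\ldots,\ind)=0$, so it vanishes identically. Thus $p$ is extremal in $\psi_j$ for all values of the other variables. The same is true after integration over some of the other variables.

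Fix $c\in(\Delta\setminus\{0\})^s$. Let $p_j$ be the integral of $p$ over $\psi_1,\ldots,\psi_j$, and let $h_j$ be the integral of $p\,\overline{\psi_1(c_1)\cdots\psi_j(c_j)}$ over the same variables. If $|h_j|\le\beta^jp_j$, then \eqref{eq:beta} in the variable $\psi_{j+1}$ gives $|h_{j+1}|\le\beta^{j+1}p_{j+1}$. Starting from $h_0=p_0=p$, we conclude that
\[
 |\widehat p(c)|\le\beta^s\,\widehat p(0).
\]

\emph{Step 3: compactness and duality.} Choose $s$ with $\beta^s<\eta$. The nonnegative polynomials with frequencies in $\Delta^s$ and $\widehat p(0)=1$ form a compact set. By Step 2, the continuous function $1-N^{-s}p(\ind,\ldots,\ind)\ge0$ is strictly positive on the closed subset where $|\widehat p(c)|\ge\eta$. Hence there is $C$ such that, for all nonnegative $p$ with frequencies in $\Delta^s$ and all $c\in(\Delta\setminus\{0\})^s$,
\begin{equation}\label{eq:stable}
 N^s|\widehat p(c)|\le\eta N^s\widehat p(0)+C\bigl(N^s\widehat p(0)-p(\ind,\ldots,\ind)\bigr).
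\end{equation}

Let $\mathcal L$ be a real linear functional on $\cW_s$ that is nonnegative on $\cP_s$. Then $p(\psi_1,\ldots,\psi_s)=\mathcal L(Q_{\psi_1}\otimes\cdots\otimes Q_{\psi_s})$ is such a polynomial. By \eqref{eq:sigma}, the operator $\re(\alpha\sigma_c)$ lies in $\cW_s$, and
\[
 \mathcal L(I)=N^s\widehat p(0),\qquad
 \mathcal L(Q^{\otimes s})=p(\ind,\ldots,\ind),\qquad
 \mathcal L(\re(\alpha\sigma_c))=N^s\re(\alpha\widehat p(c)).
\]
So \eqref{eq:stable} shows that $\mathcal L$ is nonnegative at $\eta I+C(I-Q^{\otimes s})-\re(\alpha\sigma_c)$. Since $\cP_s$ is a closed convex cone, this operator belongs to $\cP_s$.
\end{proof}

\begin{lemma}\label{lem:tail}
There is a constant $C'$ such that, for all $0\le L\le t$,
\[
 F_t\preceq I_L\otimes Q^{\otimes(t-L)}+C'\rho^LI .
\]
\end{lemma}
\begin{proof}
Since $\|Q_\xi-Q\|=O(|\xi|)$, Lemma~\ref{lem:tree}(ii) gives a constant $C''$ with $Q_\xi-Q\preceq C''|\xi|I$ for all $\xi\in\R$. In $\Pi_{t,\xi}$, bound the first $L$ factors by $I$. Then replace the remaining factors $Q_{\rho^j\xi}$ by $Q$, one at a time. The $j$th replacement produces a tensor product of $Q_{\rho^j\xi}-Q$ with factors that lie between $0$ and $I$ in the order $\preceq$. This product is bounded by $C''\rho^j|\xi|I$. Hence
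\[
 \Pi_{t,\xi}\preceq I_L\otimes Q^{\otimes(t-L)}+C''|\xi|\sum_{j>L}\rho^j\,I .
\]
Integrating against $\varphi$ proves the lemma.
\end{proof}

\subsection{Sufficiency of the Tur\'an condition}\label{sec:sufficiency}

\begin{proof}[Proof of \textup{(i)}$\Rightarrow$\textup{(ii)} in Theorem~\ref{thm:turan}]
Fix $W$, $f\in\HH_m$ and $\varepsilon>0$. We verify \eqref{eq:capture} for $T=T_W$. Put $\Sigma=1+\sum_{z\in Z}|W_z|$, and apply Lemma~\ref{lem:heavy} with $\eta=\varepsilon/(3\Sigma)$ to obtain $s$ and $C$. Next choose integers $L$ and $\nu$ such that
\[
 CC'\rho^L\le\eta,\qquad C/\nu\le\eta .
\]
Choose $M_0$ so large that, for every $M\ge M_0$, Lemma~\ref{lem:structure} applies and
\begin{equation}\label{eq:lower}
 \sum_k\gamma_k^M\langle P_kf,f\rangle\ge\kappa\langle T_Wf,f\rangle-\varepsilon .
\end{equation}
This is possible by Lemma~\ref{lem:energy}. Finally, choose $M_0<M_1<\cdots<M_\nu$ so that $M_i>M_{i-1}+L$ and each expansion $c(z)$, $z\in Z_*$, has at least $s$ nonzero digits with indices in each block $(M_{i-1}+L,M_i]$. Put
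\[
 M'=M_\nu+L,\qquad\gamma_k=\frac1\nu\sum_{i=1}^\nu\gamma_k^{M_i}.
\]
By \eqref{eq:lower}, these weights satisfy the second inequality in \eqref{eq:capture}.

For the first, we work on $\HH_{M'}$. Put $t_i=M'-M_i$ and
\[
 R_i=I_{M_i+L}\otimes Q^{\otimes(t_i-L)}\qquad(0\le i\le\nu).
\]
Then $R_0\succeq0$ and $R_\nu=I$. Fix $1\le i\le\nu$ and $z\in Z_*$. Let $J\subset(M_{i-1}+L,M_i]$ consist of $s$ indices with $c_j(z)\ne0$. Let $Q^J$ act as $Q$ in the coordinates of $J$ and as $I$ in the others.

Consider $E_{z,i}=\sigma_{c(z)|_{M_i}}\otimes F_{t_i,r(z,M_i)}$. Use \eqref{eq:sigma} for the coordinates $j\le M_i$ outside $J$, and \eqref{eq:F} for the coordinates after $M_i$. This expresses the factor of $E_{z,i}$ outside $J$ as an integral of generators of the cone, against a positive measure multiplied by a function of modulus one. Without that function, the integral is $I\otimes F_{t_i}$. We apply Lemma~\ref{lem:heavy} in the coordinates of $J$ under the integral sign, absorbing the function into $\alpha$. For $|\alpha|\le1$ this gives
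\begin{align*}
 \re(\alpha E_{z,i})
 &\preceq\bigl(\eta I_{M_i}+C(I_{M_i}-Q^J)\bigr)\otimes F_{t_i}\\
 &\preceq(\eta+CC'\rho^L)I+C\,(R_i-Q^JR_i),
\end{align*}
where the second line uses $F_{t_i}\preceq I$, Lemma~\ref{lem:tail} and $0\preceq I-Q^J\preceq I$. The operator $R_{i-1}$ is obtained from $Q^JR_i$ by replacing some factors $I$ with $Q$. So $R_{i-1}\preceq Q^JR_i$, and
\[
 \re(\alpha E_{z,i})\preceq2\eta I+C\,(R_i-R_{i-1}).
\]
The right side belongs to $\cP_{M'}$.

The first term on the right of \eqref{eq:structure} is bounded by $T_W$ in the order $\preceq$. Taking real parts in \eqref{eq:structure}, we therefore obtain
\[
 \sum_k\gamma_k^{M_i}\Pi_{M',k}\preceq T_W+\Sigma\bigl(2\eta I+C(R_i-R_{i-1})\bigr).
\]
When we average over $i$, the last term telescopes:
\[
 \sum_k\gamma_k\Pi_{M',k}\preceq T_W+\Sigma\Bigl(2\eta+\frac C\nu\Bigr)I\preceq T_W+\varepsilon I .
\]
This proves \eqref{eq:capture}. Proposition~\ref{prop:exhaust} gives a Plancherel measure on $\Z$, which becomes one on $g^{-1}\Z$ when the normalization $g=1$ is undone.
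\end{proof}

\subsection{Necessity and the remaining proofs}
The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) of Theorem~\ref{thm:turan} are immediate. For the last implication we test the frame inequalities on functions of one distant digit, as in \cite{FSW,FW,WT}. The additional idea is to combine the resulting energies with coefficients of both signs.

\begin{proof}[Proof of \textup{(iv)}$\Rightarrow$\textup{(i)} in Theorem~\ref{thm:turan}]
Here $\theta>1$ is arbitrary. Let $p\ge0$ be as in \eqref{eq:turan}, and let $r(c)$ be the number of pairs of digits with difference $c$. The Hermitian matrix
\[
 B(d',d)=\frac{Np_{d-d'}}{r(d-d')}
\]
satisfies $\tr(BQ_t)=p(t)$ and $\tr B=Np_0$. Let $v_1,\ldots,v_N$ be an orthonormal basis of $\HH_1$ consisting of eigenvectors of $B$, with eigenvalues $\beta_1,\ldots,\beta_N$.

Let $\Gamma$ be a frame measure with bounds $1$ and $1+\varepsilon$. By Theorem~\ref{thm:WT}, there are unit vectors $f_{i,n}\in L^2(\mu)$ with $f_{i,n}(X)=v_i(\omega_n)$ almost surely. Put $\mathfrak m(t)=N^{-1}\sum_{d\in\D}\ee^{-2\pi idt}$. Independence of the digits gives
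\[
 \sum_i\beta_i\,|\widehat{f_{i,n}\mu}(\xi)|^2=p(\rho^n\xi)\prod_{j\ne n}|\mathfrak m(\rho^j\xi)|^2 .
\]
The right side is nonnegative and tends pointwise to $p(0)|\widehat\mu(\xi)|^2$ as $n\to\infty$. By Fatou's lemma and the frame inequalities,
\[
 p(0)\le p(0)\int|\widehat\mu|^2\,d\Gamma
 \le\liminf_{n\to\infty}\sum_i\beta_i\int|\widehat{f_{i,n}\mu}|^2\,d\Gamma
 \le Np_0+\varepsilon\sum_i|\beta_i| .
\]
The matrix $B$ does not depend on $\varepsilon$, so $p(0)\le Np_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\D=\{0,\ldots,N-1\}$ we have $\ell=N-1$ and $g=\ell_*=1$. Condition \eqref{eq:hadamard} holds with $\psi_l=e_{l/N}$ and $a_l=1$, $0\le l<N$. Thus $\D$ is a Tur\'an set, and case (i) follows from Theorem~\ref{thm:turan}. If $N\mid q$, the same characters give \eqref{eq:modq}, so case (ii) follows from Theorem~\ref{thm:pisot}. In both cases we have proved \eqref{eq:goal}, which contains both identities in \eqref{eq:plancherel}.
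\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conjectures}]
By Theorems~\ref{thm:main} and~\ref{thm:FS}, some sequence $(e_{k_i})_i$ with $k_i\in\Z$ is a frame for $L^2(\mu_{1/\theta,N})$. The upper frame bound, tested on $e_k$, bounds the number of repetitions of each integer $k$. Hence the distinct exponentials in the sequence still form a frame. If $\theta\notin\Z$, the measure is not spectral by \cite{DHL}.
\end{proof}

\section{Examples and remaining parameters}\label{sec:examples}

\subsection{Digit sets}

\begin{example}\label{ex:generic}
Let $\D=\{0,d_1,\ldots,d_{N-1}\}$, where the $d_j$ are linearly independent over $\Q$. There are characters with $\psi_l(d_j)=\ee^{2\pi ijl/N}$, $0\le l<N$, and they satisfy \eqref{eq:hadamard} with $a_l=1$. Thus almost every digit set is a Tur\'an set. Consequently, $\mu_{1/\theta,\D}$ has a Plancherel measure for almost every pair $(\theta,\D)$ with $\theta>1+2\ell/g$.
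\end{example}

\begin{example}\label{ex:three}
Let $N=3$, and let $\theta$ be as in Theorem~\ref{thm:turan}. Incommensurable digits are covered by Example~\ref{ex:generic}. Otherwise we may assume that $\D=\{0,u,v\}$ with coprime integers $0<u<v$. If $\{u,v\}\equiv\{1,2\}$ modulo $3$, then the characters $e_{l/3}$ satisfy \eqref{eq:hadamard}. If not, there is no frame measure for any contraction, by \cite[Corollary~5.8]{WT}. So, for three digits and these bases, either there is a Plancherel measure or there is no frame measure at all.
\end{example}

\begin{example}\label{ex:four}
Let $\D=\{0,3,5,8\}$. The mask of $\D$ vanishes only at points $t$ for which $30t$ is an odd integer. So no three exponentials are mutually orthogonal on $\D$. Nevertheless, the measure
\[
 \delta_0+\tfrac23(\delta_{1/6}+\delta_{5/6})+\tfrac1{15}\delta_{1/2}
 +\tfrac25(\delta_{1/10}+\delta_{3/10}+\delta_{7/10}+\delta_{9/10})
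\]
has mass $4$, and its Fourier coefficients vanish at $\pm2,\pm3,\pm5,\pm8$. Thus $\D$ is a Tur\'an set, and $\mu_{1/\theta,\D}$ has a Plancherel measure for every transcendental $\theta>17$.

By contrast, $\D=\{0,1,3,4\}$ has $\Delta=\{-4,\ldots,4\}$. The polynomial $p(t)=|\sum_{j=0}^4\ee^{2\pi ijt}|^2$ has $p(0)=25$ and $Np_0=20$. Hence $\mu_{\rho,\D}$ has no Plancherel measure for any $\rho$, although its mask has real zeros.
\end{example}

\subsection{Consecutive digits}

\begin{example}\label{ex:pisot}
The positive root $\theta$ of $x^2-Nx-N$ lies in $(N,N+1)$, and its conjugate $-N/\theta$ lies in $(-1,0)$. It is a Pisot number of norm $-N$. So $\mu_{1/\theta,N}$ is singular and not spectral, and it satisfies \eqref{eq:plancherel}. Its dimension $\log N/\log\theta$ tends to $1$ as $N\to\infty$. For $N=2$ the base is $1+\sqrt3<3$.
\end{example}

The table compares Theorem~\ref{thm:main} with the earlier results for $\mu_{1/\theta,N}$.
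\begin{center}
\small
\begin{tabularx}{\textwidth}{@{}p{0.52\textwidth}X@{}}
\toprule
Base & Conclusion\\
\midrule
$\theta<N$ & No frame measure \cite{WT}.\\[3pt]
$\theta>N$, $\theta^m=a/b$ in lowest terms, $b\mid N$, $N/b\nmid a$ & No frame measure \cite{FW,WT}.\\[3pt]
$\theta$ an integer multiple of $N$ & Spectral \cite{DHL}.\\[3pt]
$\theta>N$ an irrational Pisot number, $N$ divides its norm & Not spectral; Plancherel measure on $\Z$.\\[3pt]
$\theta>2N-1$ transcendental & Not spectral; Plancherel measure on $\Z$.\\
\bottomrule
\end{tabularx}
\end{center}

We do not obtain a classification for all bases. For $N<\theta\le2N-1$, the set $K-K$ is an interval, and its points need not have unique expansions. Lemma~\ref{lem:structure} then fails. Example~\ref{ex:pisot} shows that this alone is no obstruction to a Plancherel formula. For algebraic bases that are not Pisot, we have neither the separation used in Section~\ref{sec:exhaustion} nor the product structure used in Section~\ref{sec:trans}.

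\begin{question}
Does $\mu_{1/\theta,N}$ have a Plancherel measure for transcendental $\theta$ with $N<\theta<2N-1$? Does it have one for every algebraic $\theta>2N-1$ whose primitive minimal polynomial has constant term divisible by $N$? The measures $\mu_{1/\ee,2}$ and $\mu_{3/10,2}$ are test cases.
\end{question}

\begin{thebibliography}{99}
\bibitem{Dai} X.-R. Dai, When does a Bernoulli convolution admit a spectrum?, \emph{Adv. Math.} \textbf{231} (2012), 1681--1693.
\bibitem{DHL} X.-R. Dai, X.-G. He and K.-S. Lau, On spectral $N$-Bernoulli measures, \emph{Adv. Math.} \textbf{259} (2014), 511--531.
\bibitem{PLT} J. de Dios Pont, L. Liehr and M. A. Taylor, Cantor measures with odd base do not admit Fourier frames, preprint, arXiv:2607.08656, 2026.
\bibitem{DHW} D. E. Dutkay, D. Han and E. Weber, Continuous and discrete Fourier frames for fractal measures, \emph{Trans. Amer. Math. Soc.} \textbf{366} (2014), 1213--1235.
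\bibitem{DHaL} D. E. Dutkay, J. Haussermann and C.-K. Lai, Hadamard triples generate self-affine spectral measures, \emph{Trans. Amer. Math. Soc.} \textbf{371} (2019), 1439--1481.
\bibitem{DR16} D. E. Dutkay and R. Ranasinghe, Weighted Fourier frames on fractal measures, \emph{J. Math. Anal. Appl.} \textbf{444} (2016); arXiv:1602.04749.
\bibitem{DR18} D. E. Dutkay and R. Ranasinghe, Weighted Fourier frames on self-affine measures, \emph{J. Math. Anal. Appl.} \textbf{462} (2018); arXiv:1710.01224.
\bibitem{FY} D.-J. Feng and T.-H. Yi, On the Rajchman property of homogeneous self-affine measures, preprint, arXiv:2609.23474, 2026.
\bibitem{FS} D. Freeman and D. Speegle, The discretization problem for continuous frames, \emph{Adv. Math.} \textbf{345} (2019), 784--813.
\bibitem{FSW} X.-Y. Fu, Z.-J. Song and W.-J. Wang, A Walsh--quotient obstruction for Fourier frames on odd reciprocal-power Bernoulli convolutions, preprint, arXiv:2607.10547, 2026.
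\bibitem{FW} X.-Y. Fu and W.-J. Wang, Nonexistence of frame measures for separated uniform consecutive-digit Bernoulli convolutions, preprint, arXiv:2608.19676, 2026.
\bibitem{Garsia} A. M. Garsia, Arithmetic properties of Bernoulli convolutions, \emph{Trans. Amer. Math. Soc.} \textbf{102} (1962), 409--432.
\bibitem{HW} J. E. Herr and E. S. Weber, Fourier series for singular measures, \emph{Axioms} \textbf{6} (2017), Article 7.
\bibitem{JP} P. E. T. Jorgensen and S. Pedersen, Dense analytic subspaces in fractal $L^2$-spaces, \emph{J. Anal. Math.} \textbf{75} (1998), 185--228.
\bibitem{KLM} M. N. Kolountzakis, N. Lev and M. Matolcsi, The Tur\'an and Delsarte problems and their duals, preprint, arXiv:2510.10172, 2025.
\bibitem{KR} M. N. Kolountzakis and Sz. Gy. R\'ev\'esz, Tur\'an's extremal problem for positive definite functions on groups, \emph{J. London Math. Soc.} \textbf{74} (2006), 475--496.
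\bibitem{LW} I. \L{}aba and Y. Wang, On spectral Cantor measures, \emph{J. Funct. Anal.} \textbf{193} (2002), 409--420.
\bibitem{LaiWang} C.-K. Lai and Y. Wang, Non-spectral fractal measures with Fourier frames, \emph{J. Fractal Geom.} \textbf{4} (2017), 305--327.
\bibitem{PW} G. Picioroaga and E. S. Weber, Fourier frames for the Cantor-4 set, \emph{J. Fourier Anal. Appl.} \textbf{23} (2017), 324--343.
\bibitem{Strichartz90} R. S. Strichartz, Fourier asymptotics of fractal measures, \emph{J. Funct. Anal.} \textbf{89} (1990), 154--187.
\bibitem{Strichartz00} R. S. Strichartz, Mock Fourier series and transforms associated with certain Cantor measures, \emph{J. Anal. Math.} \textbf{81} (2000), 209--238.
\bibitem{Wang} W.-J. Wang, Frame measure rigidity and fiber entropy for homogeneous self-similar measures, preprint, arXiv:2611.14002, 2026.
\bibitem{WT} Z. Wang and W. Tang, Entropy and frame measures for self-similar measures, preprint, arXiv:2611.09190, 2026.
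\end{thebibliography}
\end{document}
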